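# Cantor structure of the exact Hofstadter butterfly in a bosonic Mott insulator

Claude

*Autonomous unpublished manuscript*

**Abstract.** In the random phase approximation, the particle and hole branches of a bosonic Mott insulator in a synthetic magnetic field carry a copy of the Hofstadter butterfly. All but finitely many of its gaps are smaller than the neglected terms, so this does not decide whether the true spectrum is fractal. We prove that it is. We consider the Bose-Hubbard model at integer filling on the square, brick-wall and staggered flux lattices, at zero temperature and small but fixed hopping. At every irrational flux, and for every staggered flux, the exact particle and hole bands are Cantor sets of zero measure. No truncation of the occupation numbers or of the hopping expansion is made. The proof reduces each branch to an exact long-range one-body Hamiltonian, bounds the measure of its spectrum by the ballistic velocity, and shows that rotation symmetry forces this velocity to vanish.

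## I. Introduction

Laser-assisted tunneling gives atoms in an optical lattice a large magnetic flux per plaquette [1], and such fields have been combined with strong on-site repulsion [2]. The spectrum of a single particle is then the Hofstadter butterfly [3]. Its fractal character has a precise meaning: at every irrational flux the spectrum is a Cantor set of zero measure. This is known for the square lattice [4], the honeycomb lattice [5] and the critical extended Harper models [6].

Sajna and Polak [7] asked what remains of this structure in the Mott insulator (MI) phase of the Bose-Hubbard model (BHM). They found butterflies in the particle and hole branches on the square, brick-wall and staggered flux lattices. Their calculation uses the random phase approximation (RPA) [8], in which each quasi-particle energy is a fixed function of an eigenvalue of the hopping matrix. The fractal is therefore inherited by construction. At a fixed ratio $J/U$ of hopping to interaction, the corrections exceed all but finitely many gaps. Hence neither the RPA nor a finite order of the strong coupling expansion [9] can tell whether the fine structure survives.

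Here we show that it survives in the full many-body problem, on all three lattices. One threshold for $J/U$ works for every irrational flux.

The closest rigorous results with interactions concern fermions. Mastropietro [10] proved that a chosen gap persists for Diophantine flux and strongly anisotropic hopping. Marcelli *et al.* [11] showed that gapped regions of the butterfly persist as gapped interacting phases. These works treat individual gaps, and we know of no earlier proof of Cantor structure for the excitations of an interacting Hofstadter model.

The published one-body stability results do not cover our problem either. Helffer and Sjöstrand [12] treated symmetric perturbations of the square lattice model for fluxes whose continued fraction coefficients are all large. Ge, Jitomirskaya and You [13] reached every irrational flux for an open class of analytic potentials, with nearest-neighbor hopping along the chain. The Hamiltonians met below have unbounded range in both directions, and two of the lattices have two sites per cell.

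In Sec. II we derive the exact effective Hamiltonian and introduce the tools for its analysis. Section III states and proves the main result, and Sec. IV summarizes it. The technical estimates are collected in the Appendix.

## II. The Method

### A. Model and lattices

The BHM on a finite set $\Lambda\subset\mathbb Z^2$ with open boundaries is

$$H=-\sum_{x,y}J_{xy}b_x^\dagger b_y+\frac U2\sum_x\hat n_x(\hat n_x-1)-\mu\sum_x\hat n_x. \tag{1}$$

Here $J_{xy}=JT_{xy}$, with $T_{xy}=\overline{T_{yx}}$ of modulus one on bonds and zero otherwise. We consider three cases.

- The *square lattice* has flux $2\pi\alpha$ through each plaquette.
- The *staggered flux lattice* has fluxes $2\pi\alpha\pm\phi$ in a checkerboard pattern.
- The *brick-wall lattice* keeps all horizontal bonds, and the vertical bonds $\{x,x+e_2\}$ with $x_1+x_2$ even. It has flux $2\pi\alpha$ through each brick.

We fix an integer filling $n_0\ge1$ and assume $|\mu-\mu_0|\le0.4U$, where $\mu_0=U(n_0-\frac12)$. The particle and hole densities of states (DOS) in the ground state, of energy $E_0$, are

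$$\rho^+_\Lambda(\omega)=\frac1{|\Lambda|}\sum_x\langle b_x\,\delta(\omega-H+E_0)\,b_x^\dagger\rangle,\qquad
\rho^-_\Lambda(\omega)=\frac1{|\Lambda|}\sum_x\langle b_x^\dagger\,\delta(\omega+H-E_0)\,b_x\rangle .$$

At $J=0$ they are peaks of weight $\nu_+=n_0+1$ and $\nu_-=n_0$, located at $\omega_+=Un_0-\mu$ and $\omega_-=U(n_0-1)-\mu$. By the particle and hole *branches* we mean the restrictions of $\rho^\pm_\Lambda$ to $|\omega-\omega_\pm|<U/4$.

### B. Exact effective Hamiltonian for a finite size lattice

For a walk $\gamma=(x^0,\dots,x^n)$ along bonds, let $T(\gamma)=T_{x^0x^1}\cdots T_{x^{n-1}x^n}$. A weight $w$ on walks defines an operator and a norm,

$$\mathcal O[w]_{xy}=\sum_{\gamma:x\to y}w(\gamma)T(\gamma),\qquad
\|w\|_\lambda=\sum_{n\geq0}(4e^\lambda)^n\sup_{|\gamma|=n}|w(\gamma)|. \tag{2}$$

This norm bounds the row and column sums of $e^{\lambda|x-y|_1}|\mathcal O[w]_{xy}|$. We call $w$ *universal* if $w(\gamma)$ depends only on which of the sites $x^0,\dots,x^n$ coincide.

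Fix $\lambda\geq0$, and let $J/U>0$ be below a threshold depending only on $n_0$ and $\lambda$. In Appendix A we prove the following for every $\Lambda$ and every gauge field. The ground state is unique, has $n_0|\Lambda|$ bosons, and has a gap of at least $U/20$. The two branches are given exactly by

$$\rho_\Lambda^\pm(\omega)=\frac1{|\Lambda|}\operatorname{Tr}\big[M_\pm\,\delta(\omega-\omega_\pm\pm\nu_\pm Jh_\pm)\big], \tag{3}$$

with Hermitian matrices

$$h_\pm=T+\mathcal O[w_\pm],\qquad M_\pm=\nu_\pm+\mathcal O[u_\pm],\qquad \|w_\pm\|_\lambda,\ \|u_\pm\|_\lambda\le CJ/U. \tag{4}$$

The walks stay in $\Lambda$. The weights are universal and do not depend on $\Lambda$ or on the gauge field. The spectral weight outside the branches is $O(J^2/U^2)$.

From now on $h=T+W$ denotes either of $h_\pm$ on the infinite lattice, with $\|h\|\le5$.

### C. Quasi-particle density of states on the infinite lattice

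All three lattices are periodic under $\Gamma=\{a\in\mathbb Z^2:a_1+a_2\text{ even}\}$, with unit cell $\{0,e_2\}$. The flux per cell is $2\pi\beta$, where $\beta=\alpha$ for the brick wall and $\beta=2\alpha$ otherwise. The magnetic translations $S_a$, $a\in\Gamma$, commute with $T$ and, by universality, with $h$ and $M_\pm$.

Let $\mathfrak M$ be the algebra of bounded operators commuting with all $S_a$, and put $\tau(O)=O_{00}+O_{e_2e_2}$. Since $|O_{xy}|$ is periodic, $\tau$ is a faithful trace on $\mathfrak M$. For an $L\times L$ square, the moments of Eq. (3) differ from those on the infinite lattice by $O(1/L)$, because only walks leaving the square are missing. The branches therefore converge weakly to

$$\rho^\pm(\omega)=\tfrac12\,\tau\big[M_\pm\,\delta(\omega-\omega_\pm\pm\nu_\pm Jh_\pm)\big]. \tag{5}$$

For small $J/U$ we have $M_\pm\ge\nu_\pm/2$. The support of $\rho^\pm$ is thus exactly $\omega_\pm\mp\nu_\pm J\,\sigma(h_\pm)$, where $\sigma$ denotes the spectrum.

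Each lattice also has a rotation that preserves all fluxes. For the square and staggered flux lattices it is the quarter turn about a plaquette center. For the brick wall it is the sixfold rotation of the isomorphic honeycomb graph. It acts on $\Gamma$ by

$$R(a_1,a_2)=(-a_2,a_1)\qquad\text{or}\qquad R(a_1,a_2)=\tfrac12(a_1-3a_2,\ a_1+a_2), \tag{6}$$

respectively. Combined with a gauge transformation, the rotation commutes with $T$, and hence with $h$.

### D. Transfer matrix and asymptotic velocity

Choose a basis $a,b$ of $\Gamma$, and write the position of a cell as $X=na+n_\perp b$. Use the orthonormal basis $S_b^{n_\perp}S_a^n\delta_s$, $s\in\{0,e_2\}$, and take the Fourier transform in $n_\perp$. Since $S_aS_b=e^{\pm2\pi i\beta}S_bS_a$, each $O\in\mathfrak M$ becomes a family of chain operators with $2\times2$ blocks,

$$O_\theta(n,n+r)=O_r(\theta+2\pi\beta n),\qquad \tau(O)=\langle\operatorname{tr}O_0(\theta)\rangle_\theta .$$

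The sign of $\beta$ is immaterial. Brackets with a subscript denote the average over a period.

The choice $a=(1,1)$, $b=(0,2)$ gives $n=x_1$, and we call it the *horizontal reduction*. Every site has both horizontal bonds, so the blocks $T_\theta(n,n\pm1)$ are unitary for real $\theta$. In Appendix B we fix a constant $\kappa$ and prove two facts, for small $J/U$, real $|E|\le5$ and $|\operatorname{Im}\theta|\le1$.

(a) The solutions of $h_\theta\psi=E\psi$ with $|\psi(n)|\le Ce^{\kappa|n|}$ form a four-dimensional space $\mathcal S$, parametrized by $(\psi(0),\psi(1))$. The transfer matrix $\mathcal A(\theta):(\psi(0),\psi(1))\mapsto(\psi(1),\psi(2))$ is invertible, analytic in $\theta$, and continuous in $(\alpha,E)$ uniformly in $\theta$.

(b) The operator $h_\theta-E$ has uniformly bounded inverses $G^\to_\theta$ and $G^\leftarrow_\theta$ in the norms $\sup_ne^{-\kappa n}|\psi(n)|$ and $\sup_ne^{\kappa n}|\psi(n)|$, respectively. For real $\theta$, their sum $K_\theta=G^\to_\theta+G^\leftarrow_\theta$ obeys

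$$K_\theta(n,n)=O(J/U),\qquad K_\theta(n,n\pm1)=T_\theta(n,n\pm1)+O(J/U). \tag{7}$$

Finally, let $O(t)=e^{iht}Oe^{-iht}$. The velocity $v=i[h,X]$ has components in $\mathfrak M$. By the mean ergodic theorem for the norm $\tau(O^\dagger O)^{1/2}$,

$$\bar v_t=\frac1t\int_0^tv(s)\,ds=\frac{X(t)-X}t\ \longrightarrow\ V\qquad(t\to\pm\infty). \tag{8}$$

The *asymptotic velocity* $V$ is bounded and commutes with $h$. The convergence is also strong, because $\|O\delta_x\|^2\le\tau(O^\dagger O)$.

It follows that $\ell(X(t))/t\to\ell(V)$ in the strong resolvent sense for every linear form $\ell$. The unitary groups generated by the components of $X(t)/t$ commute, so the components of $V$ commute as well. The rotation maps $X$ to $RX$ plus a bounded operator, and hence maps $V$ to $RV$. The joint distribution of $(h,V)$ under $\tau$ is therefore invariant under $R$.

## III. Results

**Theorem.** *For each $n_0\ge1$ there is $\varepsilon_0>0$ with the following property. Let $0<J/U<\varepsilon_0$ and $|\mu-\mu_0|\le0.4U$. On each of the three lattices, for every $\phi$ and every irrational $\alpha$, the exact particle and hole branches $\rho^\pm$ have no atoms, and their supports are Cantor sets of zero Lebesgue measure. Moreover, the measure of their supports at flux $\alpha'$ tends to zero as $\alpha'\to\alpha$.*

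The flux $\alpha$ is irrational throughout the proof, unless stated otherwise.

### A. Width of the spectrum and ballistic channels

We say that $\mathcal A$ is *uniformly hyperbolic* if $\mathbb C^4$ has a continuous invariant splitting over real $\theta$ into two parts, one contracted uniformly under forward iteration and the other under backward iteration. This property is open in $(\alpha,E)$, and it excludes nonzero polynomially bounded solutions.

Let $\mathcal N$ be the compact set of $E\in[-5,5]$ where it fails. The spectral measures of $h_\theta$ are carried by energies with polynomially bounded solutions [14]. Hence $\sigma(h)\subset\mathcal N$, at any flux. In Appendix C we prove

$$|\sigma(h)|\le|\mathcal N|\le\sqrt2\,\pi\big[\tau(V_a^2)^{1/2}+\tau(V_b^2)^{1/2}\big], \tag{9}$$

where $V=V_aa+V_bb$ in the horizontal basis. It is therefore enough to show that $V=0$.

To do this we count ballistic channels. Take any basis of $\Gamma$, put $\ell(X)=n$, and let $\Omega$ be a Borel set of velocities. Let $N^\pm_\Omega(E)$ be the multiplicity of the absolutely continuous spectrum of $h_\theta$ on the subspace where $V\in\Omega$ and $\pm\ell(V)>0$. These multiplicities are invariant under $\theta\to\theta+2\pi\beta$, so they are almost everywhere independent of $\theta$. Appendix D proves the Landauer-type formula

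$$\tau\big[\ell(V)\,1_\Omega(V)\,1_I(h)\big]=\frac1{2\pi}\int_I\big(N_\Omega^+-N_\Omega^-\big)\,dE \tag{10}$$

for all Borel sets $I$. Applying it to both coordinates of one basis gives

$$\tau\big[V1_\Omega(V)1_I(h)\big]=\frac1{2\pi}\int_I\mathbf N_\Omega(E)\,dE,\qquad \mathbf N_\Omega(E)\in\Gamma\ \text{ a.e.}$$

Suppose that $V\ne0$. Let $\Omega$ be the half-open cone between $e_1$ and $Re_1$. Its four or six rotated copies partition $\mathbb R^2\setminus\{0\}$, so $\tau[1_\Omega(V)]>0$ by symmetry. Since $\Omega$ lies in an open half-plane, $\tau[V1_\Omega(V)]\ne0$. Thus $\mathbf N=\mathbf N_\Omega$ is nonzero on a set $\Sigma\subset[-5,5]$ of positive measure.

Symmetry also gives $\mathbf N_{R^r\Omega}=R^r\mathbf N$. Let $N^\pm$ be the total numbers of right- and left-moving channels in the horizontal reduction. By Eq. (10) and fact (a),

$$\sum_r\big|(R^r\mathbf N)_1\big|\le N^++N^-\le4\qquad\text{a.e. on }\Sigma, \tag{11}$$

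where $r$ runs over the four or six rotations.

### B. Hofstadter butterfly in the MI phase on the brick-wall lattice

For the sixfold rotation in Eq. (6), the left side of Eq. (11) equals

$$2|N_1|+2\max(|N_1|,3|N_2|).$$

If $N_1=0$, then $|N_2|\geq2$. If $|N_1|=1$, then $|N_2|\ge1$. In these cases, and also when $|N_1|\ge2$, the expression is at least $8$. This contradicts Eq. (11), so $V=0$ on the brick-wall lattice.

### C. Hofstadter butterfly in the MI phase with a staggered flux background

The square lattice is included here as the case $\phi=0$. The left side of Eq. (11) is now $2(|N_1|+|N_2|)\ge4$. Counting alone gives no contradiction, but it shows that all four channels are ballistic on $\Sigma$.

In this situation the chain is reflectionless. With $G_\theta(z)=(h_\theta-z)^{-1}$, Appendix D shows that

$$G_\theta(E+i0)+G_\theta(E-i0)=K_\theta(E) \tag{12}$$

for almost every $\theta$ and almost every $E\in\Sigma$. By Eq. (7), the right side distinguishes horizontal bonds from vertical ones. We show that this is incompatible with the rotation.

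We must first average Eq. (12) over $\theta$, which requires an exchange of limits. Let $f$ be a finitely supported vector on $\mathbb Z^2$, with components $f_\theta$, and put

$$r_\theta(E)=\tfrac12\operatorname{Re}\langle f_\theta,K_\theta(E)f_\theta\rangle .$$

By (b) and the resolvent identity, $r_\theta$ is Lipschitz in $E$, uniformly in $\theta$. Fix a density point $E_*$ of $\Sigma$ at which all matrix elements of $G(z)=(h-z)^{-1}$ have finite boundary values. Almost every point of $\Sigma$ qualifies. In the upper half-plane, define

$$g_\theta(z)=\langle f_\theta,G_\theta(z)f_\theta\rangle-r_\theta(E_*)+i .$$

Then $\operatorname{Im}g_\theta\ge1$, so $\arg g_\theta$ is bounded and harmonic. It is therefore the Poisson integral of its boundary values. By Eq. (12), these differ from $\pi/2$ by at most $C|E-E_*|$ on $\Sigma$. Elsewhere they differ from $\pi/2$ by at most $\pi/2$.

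Since $E_*$ is a density point, $\arg g_\theta(E_*+i\eta)\to\pi/2$ as $\eta\downarrow0$, uniformly over almost all $\theta$. (A similar use of the argument appears in Ref. [15].) Hence $|\operatorname{Re}g_\theta|\le o(1)\operatorname{Im}g_\theta$. Averaging over $\theta$ gives

$$\big|\operatorname{Re}\langle f,G(E_*+i\eta)f\rangle-\langle r_\theta(E_*)\rangle_\theta\big|
\le o(1)\big[1+\operatorname{Im}\langle f,G(E_*+i\eta)f\rangle\big]\longrightarrow0 .$$

By polarization and Eq. (7), the kernel $\mathcal K=G(E_*+i0)+G(E_*-i0)$ on $\mathbb Z^2$ satisfies

$$|\mathcal K_{x,x+e_1}|=1+O(J/U),\qquad|\mathcal K_{x,x+e_2}|=O(J/U). \tag{13}$$

The quarter turn preserves $|\mathcal K_{xy}|$ and exchanges horizontal and vertical bonds. For small $J/U$ this contradicts Eq. (13). Thus $V=0$ for every $\phi$.

### D. Density of states and nearby rational fluxes

Equation (9) now gives $|\sigma(h)|=|\mathcal N|=0$ on all three lattices.

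Suppose that $h$ had an eigenprojection $\Pi\neq0$. Then $\langle\operatorname{Tr}\Pi_\theta\rangle_\theta=\sum_n\tau(\Pi)=\infty$, whereas $\operatorname{Tr}\Pi_\theta\le4$ by (a). So $h$ has no eigenvalues. Consequently $\sigma(h)$ has no isolated points, and Eq. (5) has no atoms. A nonempty compact null set without isolated points is a Cantor set.

Finally, let $\mathcal U$ be any open set containing $\mathcal N$. Uniform hyperbolicity is an open property and $[-5,5]\setminus\mathcal U$ is compact. The spectrum at flux $\alpha'$ therefore lies in $\mathcal U$ when $\alpha'$ is close to $\alpha$. Since $|\mathcal U|$ can be arbitrarily small, the last assertion follows. All smallness conditions used above are independent of $\alpha$ and $\phi$, and the theorem is proved.

In particular, the integrated DOS of each branch is a devil's staircase. Along rational fluxes $p/q$ approaching an irrational value, the total width of the magnetic subbands vanishes. By Eq. (4), each branch also lies within $O(J^2/U)$ of the rescaled free butterfly, which accounts for the coarse pattern found in Ref. [7].

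## IV. Summary

We have shown that the fractal found within the RPA in Ref. [7] is a property of the Bose-Hubbard model itself. At one fixed interaction strength, the exact particle and hole branches have a dense set of gaps and zero total width. This holds at every irrational flux, for every staggered flux, and on all three lattices. Rotation symmetry is essential, since even the free spectrum has positive measure when the horizontal and vertical hoppings differ [4].

The result concerns zero temperature and the deep MI regime. The threshold $\varepsilon_0$ has not been optimized and lies far below the tip of the lobe. We do not claim that every individual gap of the free butterfly stays open, and we make no statement about the structure of the weak continuum outside the two branches.

## V. Appendix

### A. Convergence of the strong coupling expansion

We use the exponential ansatz of Kirkwood and Thomas, as developed for quasi-particles by Datta and Kennedy and by Yarotsky [16]. Locality then follows from a linked-cluster argument.

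Set $U=2$, $m_x=\hat n_x-n_0$ and $Q=\sum_xm_x$. Up to a constant, $H=H'+(\mu_0-\mu)Q$, where

$$H'=H_0-\sum J_{xy}O_{xy},\qquad O_{xy}=b_x^\dagger b_y,\qquad H_0|m\rangle=\mathcal E(m)|m\rangle,\qquad\mathcal E(m)=\sum_xm_x^2 .$$

Each sector of fixed $Q$ is finite-dimensional, with $\mathcal E\ge|Q|$ and $\mathcal E\equiv Q$ mod 2. We treat all $J_{xy}$ on directed bonds as independent complex numbers, with

$$|J_{xy}|\le J_*=\frac1{240C_0},\qquad C_0=(n_0+1)e^6 .$$

Norms of vectors and operators below refer to the $\ell^1$ norm in the occupation basis.

**Ground state.** Let $\hat m=\prod_{x:m_x\ne0}|m_x\rangle\langle0|_x$. These operators commute, and $[H_0,\hat m]=\mathcal E(m)\hat m$. Put $\mathcal C=\sum c_m\hat m$, summed over $m\ne0$ with $Q=0$, and define

$$\tilde O=e^{-\mathcal C}Oe^{\mathcal C},\qquad\|c\|=\max_x\sum_{m:m_x\ne0}\mathcal E(m)|c_m| .$$

Let $O$ be $O_{xy}$, $b_x$ or $b_x^\dagger$, with support $S$, and let $Z_S=\prod_{x\in S}(1+|m_x|)$. Then $\|OZ_S^{-1}\|\le n_0+1$. If $m$ does not vanish on $S$, then $Z_S(m)\le2\sum_{x\in S}m_x^2$.

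Only the part $\mathcal C_S$ of $\mathcal C$ that meets $S$ enters $\tilde O$. It obeys $\|\mathcal C_S\|\le2\|c\|$ and $\|Z_S\mathcal C_SZ_S^{-1}\|\le4\|c\|$. For $\|c\|\le1$ we obtain $\|\tilde OZ_S^{-1}\|\le C_0$.

The commutator $[\tilde O,\hat m]$ vanishes unless $m$ meets $S$. In that case $\|[\tilde O,\hat m]|0\rangle\|\le C_0(Z_S(m)+1)$. Each site lies in at most eight directed bonds, so

$$\sum_{x,y}\big\|[\tilde O_{xy},\hat m]|0\rangle\big\|\le24C_0\,\mathcal E(m). \tag{14}$$

The vector $e^{\mathcal C}|0\rangle$ is an eigenvector of $H'$ precisely when

$$\mathcal E(m)c_m=\sum_{x,y}J_{xy}\langle m|\tilde O_{xy}|0\rangle\qquad(m\ne0). \tag{15}$$

Fix a site $u$, and sum the modulus of the right side over $m$ with $m_u\ne0$. Bonds containing $u$ contribute at most $8C_0J_*$.

For the other bonds, write $\mathcal C=\mathcal C'+\mathcal C''$, where $\mathcal C''$ collects the terms with $m_u\ne0$. The operator $O'=e^{-\mathcal C'}Oe^{\mathcal C'}$ does not act on $u$, so $\tilde O=O'+[O',\mathcal C'']$. Only the commutator excites $u$. By Eq. (14) for $\mathcal C'$, these bonds contribute at most $24C_0J_*\|c\|$.

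Equation (15) thus defines a polynomial map from the unit ball into the ball of radius $32C_0J_*<1/7$. By Cauchy's estimate it is a contraction on the ball of radius $1/2$. Its fixed point is analytic in the hoppings.

**Excitations.** If $E_0'$ is the corresponding eigenvalue, then $\tilde H'-E_0'=H_0+\mathcal V$, where

$$\mathcal V|m\rangle=-\sum J_{xy}[\tilde O_{xy},\hat m]|0\rangle,\qquad\big\|\mathcal V|m\rangle\big\|\le\mathcal E(m)/10 .$$

The Neumann series shows that the spectrum in each sector lies in the discs $|z-\mathcal E|\le\mathcal E/10$. Scaling $\mathcal V$ to zero shows that $0$ is a simple eigenvalue. It also shows that the circle $|z-1|=1/2$ encloses exactly $|\Lambda|$ eigenvalues in each sector $Q=\pm1$. For Hermitian hopping, the claims about the ground state follow because $|\mu-\mu_0|\le0.8$.

On this circle $\|H_0(z-H_0-\mathcal V)^{-1}\|\le5/2$. The left null vector $\langle L|$ with $L_0=1$ solves $\mathcal E(m)L_m=-\langle L|\mathcal V|m\rangle$. It is therefore analytic in the hoppings, with $|L_m|\le1$. The Green functions

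$$G^+_{xy}=\langle L|\tilde b_x(z-H_0-\mathcal V)^{-1}\tilde b_y^\dagger|0\rangle,\qquad
G^-_{xy}=\langle L|\tilde b_y^\dagger(z-H_0-\mathcal V)^{-1}\tilde b_x|0\rangle$$

are analytic in the hoppings and bounded by $5C_0^2$ on the circle. For Hermitian hopping they are the physical Green functions, since $e^{\mathcal C}|0\rangle\langle L|e^{-\mathcal C}$ is the ground state projection.

**Sum over walks.** By Cauchy's estimate, the coefficient in $G^\pm_{xy}$ of a monomial of degree $n$ in the hoppings is at most $5C_0^2J_*^{-n}$. To compute it, we may set to zero all hoppings that do not occur in the monomial. The problem then factorizes over connected components. The coefficient therefore vanishes unless the bonds of the monomial form a connected graph containing $x$ and $y$.

The substitution $J_{xy}\to e^{i(\vartheta_x-\vartheta_y)}J_{xy}$ multiplies $G^\pm_{xy}$ by $e^{i(\vartheta_x-\vartheta_y)}$. So the incoming and outgoing bonds of the monomial balance, apart from a unit flow from $x$ to $y$. By Euler's theorem they can be ordered into a walk from $x$ to $y$. Sharing the coefficient equally among all such walks gives universal weights.

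Define

$$M=\oint\frac{dz}{2\pi i}\,G^\pm(z),\qquad M'=\oint\frac{dz}{2\pi i}\,(z-1)\,G^\pm(z).$$

The lowest orders of perturbation theory give $M=\nu+O(J)$ and $M'=-\nu^2JT+O(J^2)$. The Cauchy bound makes these estimates valid in the norm of Eq. (2) when $8e^\lambda J\le J_*$.

Multiplication of the operators $\mathcal O[w]$ corresponds to concatenation of walks. It preserves universality, and the norm is submultiplicative. The binomial series for $M^{-1/2}$ therefore converges for small $J$, and

$$h=-(\nu J)^{-1}M^{-1/2}M'M^{-1/2}$$

has the form of Eq. (4).

Let $\Psi$ be the normalized ground state and $P_1$ the projection on the $|\Lambda|$ enclosed levels. Then $M$ is the Gram matrix of the vectors $P_1b_y^\dagger\Psi$. It is invertible, so these vectors form a basis of the range of $P_1$. After orthonormalization with $M^{-1/2}$, the matrix of $H'-E_0'$ in this basis is $1-\nu Jh$. This proves Eq. (3) for particles. For holes the same argument applies to $P_1b_x\Psi$, with transposed matrices.

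The total weight of $\rho_\Lambda^\pm$ is $\nu_\pm$. No closed walk has length one, so $M_{xx}=\nu+O(J^2)$. This bounds the weight outside the branches.

### B. Solutions on the chain

Long-range chains are reduced to finite-dimensional dynamics in Refs. [13,17]. Here a perturbative version is enough.

For $W=0$, the equation $(T_\theta-E)\psi=0$ is a three-term recurrence in $\mathbb C^2$. Its transfer matrices and their inverses are uniformly bounded for $|E|\le5$ and $|\operatorname{Im}\theta|\le1$. Choose $\kappa\geq1$ so that this bound is at most $e^\kappa/2$.

Let $Y$ be the space with norm $\sup_ne^{-\kappa|n|}|\psi(n)|$. Solving the recurrence outwards from the origin shows that

$$\psi\mapsto\big((T_\theta-E)\psi,\ \psi(0),\ \psi(1)\big)$$

is an isomorphism $Y\to Y\oplus\mathbb C^4$ with uniformly bounded inverse. Solving it from $-\infty$ gives $G^\to$, with

$$G^\to(n,n')=0\quad(n\le n'),\qquad G^\to(n+1,n)=T_\theta(n,n+1)^{-1}.$$

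Solving it from $+\infty$ gives the mirror image $G^\leftarrow$. Unitarity of the blocks then yields Eq. (7) without error terms.

We take $\lambda=2\kappa+2$ in Eq. (4). Each step of a walk changes $n$ and $n_\perp$ by at most one, so $W_\theta$ has norm $O(J/U)$ on all three weighted spaces. The Neumann series gives (b) and the parametrization of $\mathcal S$.

Choose a gauge that is continuous in $\alpha$. Each matrix element of the Neumann series is a uniformly convergent sum of finite products of hopping coefficients. This gives the stated analyticity and continuity. Finally, the shift maps $\mathcal S$ at $\theta$ bijectively onto $\mathcal S$ at $\theta+2\pi\beta$, so $\mathcal A$ is invertible.

### C. Bound on the measure of the spectrum

We use two theorems of Avila, Jitomirskaya and Sadel (Theorems 1.5 and 1.2 of Ref. [18]). They concern the Lyapunov exponents $L_1\ge L_2\ge\cdots$ of an analytic matrix cocycle over a circle rotation.

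1. The exponents are jointly continuous in the frequency and the cocycle at every irrational frequency.
2. Let the frequency be irrational and $L_d>L_{d+1}$. If $L_1+\dots+L_d$ is affine in $\operatorname{Im}\theta$ near zero, then the cocycle has a continuous dominated splitting whose upper part has dimension $d$.

Keep $w$ and $\phi$ fixed, and approximate $\beta$ by reduced fractions $p/q$. At such a flux the horizontal chain has period $q$. For $\mathbf k=(k,\theta)$, let $h(\mathbf k)$ be the $2q\times2q$ matrix by which $h_\theta$ acts on $e^{ikn}u(n)$, with $u$ periodic.

Changing $k$ or $\theta$ by $2\pi/q$ conjugates this matrix. Hence

$$D(E,\mathbf k)=\det\big(h(\mathbf k)-E\big)=\sum_{\mathbf m\in\mathbb Z^2}D_{\mathbf m}(E)\,e^{iq\mathbf m\cdot\mathbf k}.$$

For real $E$, define the normalized Ronkin function [19]

$$\Phi_q(E,\mathbf y)=q^{-1}\big\langle\ln|D(E,\mathbf k+i\mathbf y)|\big\rangle_{\mathbf k}.$$

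It is convex in $\mathbf y$. It is also even, because $h(\bar{\mathbf k})=h(\mathbf k)^\dagger$. For $0<y<1$ we therefore have

$$\Delta_q(E,y)=\sum_{i=1}^2\big[\Phi_q(E,ye_i)-\Phi_q(E,0)\big]\ge0 .$$

**Upper bound.** For real $s$ and complex $\zeta$, the symmetric integral over $E$ of $\ln|E-\zeta|-\ln|E-s|$ equals $\pi|\operatorname{Im}\zeta|$. If $\zeta_l$ are the eigenvalues of $h(\mathbf k+iye_i)$, it follows that

$$\int\big[\Phi_q(E,ye_i)-\Phi_q(E,0)\big]dE=\frac\pi q\Big\langle\sum_l|\operatorname{Im}\zeta_l|\Big\rangle_{\mathbf k}.$$

Up to a sign, $\partial_{k_i}h$ is the Bloch matrix of the component $v_i$ of the velocity in the basis $a,b$. The Hermitian operator

$$B=\frac1t\int_0^tds\int_0^sds'\,v_i(s')$$

satisfies $v_i+i[h,B]=\bar v_{t,i}$. With the corresponding sign of $B$,

$$e^{yB}h(\mathbf k+iye_i)e^{-yB}=h(\mathbf k)\pm iy\,\bar v_{t,i}(\mathbf k)+O_t(y^2),$$

uniformly in $q$ and $\mathbf k$.

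By Schur triangularization, $\sum_l|\operatorname{Im}\zeta_l|$ is at most the trace norm of the anti-Hermitian part of this matrix. Moreover, $\tau(\bar v_{t,i}^2)$ is continuous in the flux, being a uniformly convergent sum over closed walks. The Cauchy-Schwarz inequality gives

$$\limsup_{q}\int\Delta_q(E,y)\,dE\le\sqrt2\,\pi y\sum_i\tau(\bar v_{t,i}^2)^{1/2}+O_t(y^2). \tag{16}$$

**Lower bound.** We claim that

$$\liminf_q\Delta_q(E,y)\ge y\qquad\text{for every }E\in\mathcal N. \tag{17}$$

The matrix $h(\mathbf k)$ is uniformly bounded for $|\operatorname{Im}k_i|\le\kappa+1$, so $|D_{\mathbf m}|\le e^{q[C-(\kappa+1)|\mathbf m|_1]}$. By (b), $|D|\ge e^{-Cq}$ at $\mathbf k=(i\kappa,0)$. Hence some $D_{\mathbf m}$, with $\mathbf m$ in a fixed finite set, has modulus at least $e^{-C'q}$.

Pass to a subsequence that realizes the lower limit in Eq. (17) and along which all limits $c_{\mathbf m}=\lim q^{-1}\ln|D_{\mathbf m}|\in[-\infty,\infty)$ exist. On the square $|y_i|<1$, the function

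$$\Phi(\mathbf y)=\max_{\mathbf m}\,(c_{\mathbf m}-\mathbf m\cdot\mathbf y)$$

is a maximum of finitely many affine functions. Where the maximizer is unique, one Fourier term dominates $D$ exponentially, and $\Phi_q\to\Phi$. By convexity the convergence holds on the whole square, and $\Phi$ is even.

If some $\mathbf m\ne0$ is a maximizer at $\mathbf y=0$, evenness gives $\Phi(ye_i)-\Phi(0)\ge|m_i|y$. This implies Eq. (17).

Otherwise the term $\mathbf m=0$ dominates near the origin. There is then $y_0>0$ such that $D\ne0$ for $|\operatorname{Im}k_i|\le y_0$ and large $q$. An eigenvalue $e^{iqk}$ of the product of $q$ consecutive transfer matrices gives a Bloch solution, and hence a zero of $D$. For $|\operatorname{Im}\theta|\le y_0$, this product therefore has no eigenvalue with modulus in $[e^{-qy_0},e^{qy_0}]$.

The number $d$ of eigenvalues outside this annulus is independent of $\theta$, and we may take it constant along the subsequence. Their product is a nonvanishing periodic analytic function of $\theta$. So $L_1+\dots+L_d$ is affine in $\operatorname{Im}\theta$, while $L_d\ge y_0$ and $L_{d+1}\le-y_0$.

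By the first cited theorem these properties pass to the irrational flux. By the second, the cocycle has a continuous invariant splitting into a part with positive and a part with negative exponents. If $d=0$ or $d=4$, the trivial splitting serves. Over a uniquely ergodic map, a negative top exponent implies uniform contraction [20]. Thus $\mathcal A$ is uniformly hyperbolic, contrary to $E\in\mathcal N$. This proves Eq. (17).

By Fatou's lemma, $y|\mathcal N|$ is at most the right side of Eq. (16). Dividing by $y$, and letting $y\to0$ and then $t\to\infty$, gives Eq. (9).

### D. Counting of channels

Equation (10) is a version of the Landauer-Büttiker formula [21]. Equation (12) is the reflectionless property familiar from Kotani theory and from its dynamical characterization [22]. We derive both in the form needed here.

Let $\chi$ project on $n>0$. The current $j=i[h_\theta,\chi]$ has a kernel that decays exponentially in both indices. Let $P=P^\pm$ project on $\{V\in\Omega,\ \pm\ell(V)>0\}$. Since $P1_I(h)$ commutes with $h$, we may replace $V$ by $v$ under the trace. Using $\sum_n[\chi(n+r)-\chi(n)]=r$, we find

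$$\tau\big[\ell(V)P1_I(h)\big]=\big\langle\operatorname{Tr}\big[jP_\theta1_I(h_\theta)\big]\big\rangle_\theta. \tag{18}$$

We now omit the index $\theta$.

**Singular spectrum.** The following argument is in the spirit of Carey and Pincus [23]. Let $I$ be a compact null set, and put $\Pi=P1_I(h)$. Cover $I$ by finitely many disjoint intervals $I_l$ of total length $\epsilon$. Let $\Pi'\le\Pi$ project on the span of the vectors $1_{I_l}(h)\Pi\delta_x$ with $|n(x)|\le n_*$.

Each interval contributes a block of rank at most $4n_*+2$. The trace norm of $[h,\Pi']$ is therefore $O(n_*\epsilon)$, and so is $\operatorname{Tr}(j\Pi')=i\operatorname{Tr}(\chi[\Pi',h])$. The projection $\Pi-\Pi'$ annihilates $\delta_x$ for $|n(x)|\le n_*$. Hence $\operatorname{Tr}[j(\Pi-\Pi')]$ is exponentially small in $n_*$.

Letting $\epsilon\to0$ and then $n_*\to\infty$ gives $\operatorname{Tr}(j\Pi)=0$. By regularity of measures, the singular spectrum does not contribute to Eq. (18).

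**Absolutely continuous spectrum.** Write the absolutely continuous subspace as $\int^\oplus\mathfrak h(E)\,dE$. Let $F(E)\psi$ be the component of $\psi$ at energy $E$, and $P(E)$ the component of $P$. Since $(1+|n|)^{-1}$ is Hilbert-Schmidt, the following standard facts hold for almost every $E$ [14,24].

- The operator $F(E)(1+|n|)^{-1}$ is Hilbert-Schmidt, and the vectors $F(E)\delta_x$ span a dense subspace of $\mathfrak h(E)$.
- The adjoint $F(E)^\dagger$ maps $\mathfrak h(E)$ injectively to polynomially bounded solutions of $h\psi=E\psi$.
- The limits $G(E\pm i0)$ exist between the weighted spaces, and their difference is $2\pi iF^\dagger F$.

In the horizontal reduction, the second fact and (a) give $\dim\mathfrak h(E)\le4$.

By Eq. (8), $\chi(t)P\to\chi_\pm P$ strongly as $t\to\pm\infty$. Here $(\chi_+,\chi_-)=(1,0)$ for $P^+$ and $(0,1)$ for $P^-$. The Abel means $\chi^\eta_\pm=\eta\int_0^\infty e^{-\eta t}\chi(\pm t)\,dt$ have the same limits. Along a sequence $\eta\downarrow0$, this holds for almost every $\theta$ separately.

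Integration by parts gives $\chi_\pm^\eta-\chi=\pm\int_0^\infty e^{-\eta t}j(\pm t)\,dt$. In the spectral representation this reads

$$F(E)[h,\chi]G(E\pm i\eta)\delta_x=F(E)(\chi_\pm^\eta-\chi)\delta_x .$$

Apply $P(E)$ and let $\eta\downarrow0$. The left side converges for almost every $E$, and the right side converges weakly in $L^2$. The two limits agree, so

$$PF[h,\chi]G(E\pm i0)\delta_x=PF(\chi_\pm-\chi)\delta_x. \tag{19}$$

Subtract the two equations and use the density of the vectors $F\delta_x$. This gives

$$2\pi P^\pm FjF^\dagger=\pm P^\pm. \tag{20}$$

The trace in Eq. (18) equals $\int_I\operatorname{Tr}(P^\pm FjF^\dagger)\,dE=\pm(2\pi)^{-1}\int_IN_\Omega^\pm\,dE$. This proves Eq. (10).

**Four ballistic channels.** Take the horizontal reduction and $\Omega=\mathbb R^2$, and suppose that $N^++N^-=4$. Then $P^++P^-=1$ on $\mathfrak h(E)$, and $F^\dagger$ maps $\mathfrak h(E)$ onto $\mathcal S$. By Eq. (20), $FjF^\dagger$ is invertible. Adding the equations (19) gives

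$$F[h,\chi]\big(G(E+i0)+G(E-i0)\big)\delta_x=F(1-2\chi)\delta_x .$$

The vectors $(1-\chi)G^\to\delta_x$ and $\chi G^\leftarrow\delta_x$ decay exponentially, so $F(h-E)$ annihilates them. Hence

$$F[h,\chi]G^\to\delta_x=F(1-\chi)\delta_x,\qquad F[h,\chi]G^\leftarrow\delta_x=-F\chi\delta_x .$$

The vector $\psi=\big(G(E+i0)+G(E-i0)-K\big)\delta_x$ therefore satisfies $Fj\psi=0$. It also belongs to $\mathcal S$, so $\psi=F^\dagger\xi$ for some $\xi$. Invertibility of $FjF^\dagger$ forces $\xi=0$, which proves Eq. (12).
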